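\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\Diff{\mathrm{Diff}} \def\id{\mathrm{id}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{clai}{Claim}
\newtheorem{ques}{Question}
\newenvironment{demo}[1][Proof]{\noindent{\bf #1: }}{\hfill$\Box$\medskip}

\title{Distortion elements in the groups of $C^1$-diffeomorphisms of the circle and of the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a $C^1$-diffeomorphism of the circle or of the compact interval is distorted in the group of $C^1$-diffeomorphisms if and only if it has no hyperbolic periodic point, and that a one-sided $C^1$-germ is distorted if and only if it is tangent to the identity.
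\end{abstract}

\section{Introduction}

Following M.~Gromov, an element $f$ of a group $G$ is called \emph{distorted} if there is a finite set $S\subset G$ such that $f\in\langle S\rangle$ and the word length $|f^n|_S$ is $o(n)$. (Elements of finite order are included.) D.~Calegari and M.~Freedman \cite{CF} discovered that irrational rotations are distorted in $\Diff^1(S^1)$. A.~Avila \cite{Av} proved that they are distorted in $\Diff^\infty(S^1)$, together with all recurrent smooth diffeomorphisms, and E.~Militon \cite{Mi} extended this to higher dimensions.

In dimension one, the known obstructions to distortion come from two subadditive quantities.
\begin{itemize}
\item The first one is
$$\|g\|=\sup\big|\log|Dg|\big|.$$
If $f$ is distorted in class $C^1$ then $\|f^n\|=o(n)$, so that $f$ has no hyperbolic periodic point.
\item In class $C^2$ one also has the total variation of $\log |Dg|$, whose growth rate along the iterates is called the \emph{asymptotic variation}. A.~Navas \cite{Na2} used it to show that a smooth diffeomorphism of the interval may be distorted in class $C^1$ and undistorted in class $C^2$; see also \cite{DE}.
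\end{itemize}

H.~Eynard-Bontemps and E.~Militon \cite{EM} proved that vanishing asymptotic variation implies distortion in $\Diff^\infty_+(S^1)$ and $\Diff^\infty_c(\RR)$. In finite regularity, H.~Eynard-Bontemps and A.~Navas \cite{EN} proved that an element of $\Diff^r_c(\RR)$, $r\geq3$, whose conjugates accumulate on the identity is distorted in class $C^{r-2}$. They record, in the introduction of that paper, that one does not know whether hyperbolic periodic points are the only obstruction in class $C^1$. They also point out that their method does not apply to the compact interval, and relate this to the problem of distortion in groups of germs.

We settle the $C^1$ question.

\begin{theo}\label{t.main}
Let $G$ be $\Diff^1(S^1)$, $\Diff^1([0,1])$ or $\Diff^1_c(\RR)$. An element of $G$ is distorted in $G$ if and only if it has no hyperbolic periodic point.
\end{theo}

In particular every $C^1$-diffeomorphism with irrational rotation number is distorted, including the Denjoy counterexamples. On the circle, Theorem~\ref{t.main} comes from an estimate which holds for arbitrary sequences.

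\begin{theo}\label{t.sequence}
There is a constant $C$ with the following property. Let $(g_j)_{j\geq1}$ be any sequence in $\Diff^1_+(S^1)$, and let $\omega_j>0$ tend to infinity, as slowly as one wishes. Then there is a finite set $S\subset\Diff^1_+(S^1)$ such that every $g_j$ belongs to $\langle S\rangle$ and
$$|g_j|_S\leq \omega_j\|g_j\|+C\log(j+1).$$
\end{theo}

For instance, the $n$-th power of a rotation has length $O(\log n)$, for all $n$, in a suitable finitely generated group. Neither term of the estimate can be removed, and $\omega_j$ cannot be replaced by a constant (Remark~\ref{r.sharp}). Embeddings of sequences of homeomorphisms or diffeomorphisms in finitely generated groups were studied in \cite{CF,Av,LM}. The new point here is the nearly optimal dependence on $\|g_j\|$.

For the compact interval one has to understand the endpoints. This is the most delicate part of the paper.

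\begin{theo}\label{t.germ}
In the group of germs at $0$ of $C^1$-diffeomorphisms of $[0,+\infty)$, a germ $f$ is distorted if and only if $Df(0)=1$. In that case there is a finite set $S$ of germs such that $|f^{2^k}|_S=O(2^k/\sqrt k)$.
\end{theo}

Nothing is assumed on the other fixed points of $f$: they may accumulate on $0$, and may be hyperbolic. We do not claim that this rate is optimal, and we obtain no rate for the compact interval. Our construction near the endpoints is specific to class $C^1$, which leaves the following problem.

\begin{ques}
For $r\geq 2$, is every $C^r$-germ tangent to the identity distorted in the group of $C^r$-germs?
\end{ques}

\subsection{Idea of the proof and organization of the paper}

C.~Bonatti and N.~Guelman \cite{BG} proved that each conjugacy class is $C^1$-dense among the circle diffeomorphisms with a given irrational rotation number. (For related results on $C^1$-limits of conjugates, see \cite{Fa,Na1}.) Their method has two parts. Along a long orbit segment the dynamics is almost affine, so it can be matched with a model, and a defect remains only at the ends of the segment. A defect can then be cut into small factors, which are placed on successive disjoint iterates of an interval. We use both parts, in order to produce short words instead of conjugacies.

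The second part gives Theorem~\ref{t.sequence}. We cut $g_j$ into about $\omega_j\|g_j\|$ factors and place them along an orbit. The result is one diffeomorphism, close to the identity, a power of which collects all the factors. These small diffeomorphisms, for all $j$, fit side by side in finitely many generators. The desired piece is then isolated by a commutator. This last device goes back to B.H.~Neumann and H.~Neumann \cite{NN}, and is also used in \cite{CF,Av}.

Near an endpoint this fails, because every generator is asymptotically linear and cannot make room by compressing. There we use the first part. On a long orbit segment, $f$ is the translation $t\mapsto t+1$ in an almost affine chart. We make this translation distorted by means of two dilations of ratios $1\pm s$, with $s$ tending to $0$; the mechanism is that the two ratios add up to $2$, a relation of the kind found in Baumslag's metabelian group \cite{Ba}. The resulting words equal the powers of $f$ except near the ends of the segments. These defects occupy a vanishing proportion of the space, so that there is room for all of them in finitely many more generators.

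Section~\ref{s.spread} treats compactly supported diffeomorphisms. Section~\ref{s.main} proves Theorem~\ref{t.sequence}, and deduces Theorem~\ref{t.main} from Theorem~\ref{t.germ}. Sections~\ref{s.segments} and~\ref{s.defects} prove Theorem~\ref{t.germ}.

\section{Spreading a diffeomorphism along an orbit}\label{s.spread}

In this section we prove the analogue of Theorem~\ref{t.sequence} for diffeomorphisms supported in a fixed interval (Proposition~\ref{p.sequence}). Its tools will be used again for the germs.

For a compact interval $I$, let $G(I)$ be the group of $C^1$-diffeomorphisms of $\RR$ which are the identity outside $I$. One has $\|gh\|\leq\|g\|+\|h\|$ and $\|g^{-1}\|=\|g\|$, and $\|g\|$ is invariant under affine conjugacy. We write $[u,v]=uvu^{-1}v^{-1}$. The letter $C$ denotes absolute constants. A family of numbers indexed by a countable set \emph{tends to} a limit if each neighborhood of the limit contains all but finitely many of them.

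\subsection{Gluing, cutting and isolating}

\begin{lemm}\label{l.basic}
\begin{enumerate}
\item Let $I_l$ be intervals with disjoint interiors, contained in a bounded interval, and let $g_l\in G(I_l)$ satisfy $\|g_l\|\to0$. The map $\prod_l g_l$, equal to $g_l$ on $I_l$ and to the identity elsewhere, is a $C^1$-diffeomorphism of norm $\sup\|g_l\|$. Its derivative is $1$ outside the interiors of the $I_l$.

\item Let $g$ be a $C^1$ map on $[a,b]$ with $Dg>0$. Let $a'<\min(a,g(a))$ and $b'>\max(b,g(b))$. Assume that $Dg$ and the two slopes $\frac{g(a)-a'}{a-a'}$, $\frac{b'-g(b)}{b'-b}$ belong to $[e^{-L},e^L]$. Then for every $\eta>0$, $g$ extends to an element of $G([a',b'])$ of norm at most $L+\eta$.

\item Let $B$ be a compact interval, and let $Y,Y'$ be closed sets such that $B,Y,Y'$ are pairwise disjoint. Let $u,v$ be increasing homeomorphisms supported in $B\cup Y$ and $B\cup Y'$ respectively. Then $[u,v]$ is supported in $B$, where it is the commutator of the restrictions of $u$ and $v$.
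\end{enumerate}
\end{lemm}

\begin{demo}
(1) The series $\sum(g_l-\id)$ converges in the $C^1$-topology, and the derivative of the limit map is positive.

(2) Extend $g$ affinely on $[a',a]$ and $[b,b']$. Make the derivative continuous by changing it on tiny intervals next to the four corners, outside $(a,b)$. Then restore its integrals on $[a',a]$ and $[b,b']$ by an arbitrarily small correction.

(3) Split $u$ and $v$ into their parts on $B$, $Y$ and $Y'$. Maps with disjoint supports commute.
\end{demo}

We will often apply item (3) with $\delta>|B|$, an integer $N\geq1$, and
\begin{equation}\label{e.steps}
Y=\bigcup_{0<|e|<N}(B+e\delta),\qquad Y'=\bigcup_{e\neq0}(B+eN\delta)\qquad(e\in\ZZ).
\end{equation}

The next lemma cuts a diffeomorphism into $N$ factors of size $O(\|g\|/N)$. The interpolation of $\log Dg$ on which it rests is classical; compare \cite{Co}.

\begin{lemm}\label{l.path}
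For every $g\in G([0,1])$ there is a path $(g_t)_{t\in[0,1]}$ in $G([0,2])$, from $\id$ to $g$, such that $\|g_tg_{t'}^{-1}\|\leq2\|g\|\,|t-t'|$.
\end{lemm}

\begin{demo}
Fix a continuous function $\chi$ supported in $[1,2]$, with $0\leq\chi\leq2$ and $\int\chi=1$. Put $c_t=1-\int_0^1(Dg)^t$. By concavity $c_t\geq0$, and hence $|\partial_tc_t|\leq\|g\|$. Moreover $c_0=c_1=0$.

Define $g_t$ by $g_t(0)=0$ and by its derivative, which is $(Dg)^t$ on $[0,1]$ and $1+c_t\chi$ elsewhere. Then $g_t\in G([0,2])$ and $|\partial_t\log Dg_t|\leq2\|g\|$. One concludes by noting that $\|g_tg_{t'}^{-1}\|=\sup|\log Dg_t-\log Dg_{t'}|$.
\end{demo}

\subsection{Commutators of controlled size}

The group $\Diff^1_c(\RR)$ is perfect, by J.~Mather \cite{Ma}; see also T.~Tsuboi \cite{Ts}. We need bounds on the entries of the commutators, so we give a proof. It uses an infinite repetition argument in the spirit of these authors.

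\begin{lemm}\label{l.comm}
There is an integer $K$ such that every $g\in G([0,1])$ is a product of $K$ commutators of elements of $G([-10,10])$, all of norm at most $C(\|g\|+\|g\|^{1/2})$.
\end{lemm}

\begin{demo}
Assume $g\neq\id$. Let $I=[0,8]$ and $J=[0,2]$. The maps $x\mapsto x/8+3$ and $x\mapsto x/8+5$ are time-one maps of affine vector fields vanishing at a point of $I$. Cutting these fields off outside $I$, we get smooth flows $\varphi_0^t,\varphi_1^t$ in $G([-10,10])$. For $t\geq0$ they send $I$ affinely into $I$. Write $\varphi_i=\varphi_i^1$, and $\varphi_\alpha=\varphi_{i_1}\cdots\varphi_{i_n}$ for a finite binary word $\alpha=i_1\dots i_n$. The intervals $J$, $\varphi_0(I)$, $\varphi_1(I)$ are disjoint, so the intervals $\varphi_\alpha(J)$ are pairwise disjoint.

We define $\gamma_\alpha\in G(J)$ from the path of Lemma~\ref{l.path}. Put $\gamma_\emptyset=g_1g_0^{-1}=g$. If $\gamma_\alpha=g_{t'}g_t^{-1}$ and $t''=(t+t')/2$, put
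$$\gamma_{1\alpha}=g_{t'}g_{t''}^{-1},\qquad \gamma_{0\alpha}=g_{t''}g_t^{-1}.$$
Thus $\gamma_\alpha=\gamma_{1\alpha}\gamma_{0\alpha}$ and $\|\gamma_\alpha\|\leq2^{1-|\alpha|}\|g\|$. By Lemma~\ref{l.basic}(1),
$$F=\prod_\alpha\varphi_\alpha\gamma_\alpha\varphi_\alpha^{-1}\quad\mbox{and}\quad F_i=\prod_\alpha\varphi_\alpha\gamma_{i\alpha}\varphi_\alpha^{-1}\quad(i=0,1)$$
belong to $G(I)$, and $\|F_i\|\leq\|g\|$. On the one hand $F=F_1F_0$. On the other hand, sorting the words by their first letter, $F=g\,(\varphi_0F_0\varphi_0^{-1})(\varphi_1F_1\varphi_1^{-1})$, and these three factors commute. Hence
\begin{equation}\label{e.g}
g=F_1F_0\,(\varphi_0F_0^{-1}\varphi_0^{-1})(\varphi_1F_1^{-1}\varphi_1^{-1}).
\end{equation}

It remains to replace the $\varphi_i$ by small maps. Let $M=\lceil\|g\|^{-1/2}\rceil$ and $s_i=\varphi_i^{1/M}$, so that $\|s_i\|\leq C\|g\|^{1/2}$. For $0\leq l\leq M$, the map $a_l=s_i^lF_i^{-1}s_i^{-l}$ is an affine conjugate of $F_i^{-1}$. Therefore $A_i=a_{M-1}\cdots a_1a_0$ satisfies
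$$\|A_i\|\leq M\|g\|\leq\|g\|+\|g\|^{1/2}.$$
As $s_iA_is_i^{-1}=a_M\cdots a_1$, we have
$$\varphi_iF_i^{-1}\varphi_i^{-1}=a_M=s_iA_is_i^{-1}F_i^{-1}A_i^{-1}.$$
Substituting in (\ref{e.g}), we get $g$ as a fixed word in the six maps $F_i,s_i,A_i$, in which each letter has total exponent zero. In the free group, such a word is a product of a fixed number of commutators of fixed words. This gives the lemma.
\end{demo}

\subsection{Sequences with a common compact support}

\begin{prop}\label{p.sequence}
Let $I$ be a compact interval containing a compact interval $J$ in its interior. Let $(g_j)_{j\geq1}$ be a sequence in $G(J)$ and let $\omega_j>0$ tend to infinity. Then there is a finite set $S\subset G(I)$ such that $g_j\in\langle S\rangle$ and
$$|g_j|_S\leq\omega_j\|g_j\|+C\log(j+1)\quad\mbox{for every } j.$$
\end{prop}

\begin{demo}
We may assume $J=[0,1]$. We first send the endpoints of $I$ to infinity, by the usual flattening trick of Muller and Tsuboi. Choose a $C^1$-diffeomorphism $\psi$ from $\RR$ onto the interior of $I$, equal to the identity on $J$, with $D\psi(x)=1/(|x|\log^2|x|)$ for large $|x|$. Let $\mathcal A$ be the group of increasing $C^1$-diffeomorphisms $g$ of $\RR$ such that
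$$Dg(x)\,D\psi(g(x))/D\psi(x)\to1\quad\mbox{as }|x|\to\infty.$$
Conjugacy by $\psi$ embeds $\mathcal A$ in $G(I)$ and fixes every $g_j$. So it is enough to find $S$ in $\mathcal A$.

The group $\mathcal A$ contains every $g$ such that $g-\id$ is bounded and $Dg\to1$ at infinity. It also contains the dilation $\Delta(x)=2x$. We put in $S$ the maps $\Delta$ and $c(x)=x+10$, and a diffeomorphism $h$ such that $h=\id$ on $[-1,1]$ and $h(x)=x+5$ for $|x|\geq9$. Since $\Delta c\Delta^{-1}=c^2$, we have $|c^j|_S\leq C\log(j+1)$.

Let $\nu_j>0$ tend to infinity, and put $N_j=\lceil\nu_j(1+\|g_j\|)\rceil$. By Lemma~\ref{l.comm}, $g_j$ is a product of $K$ commutators whose entries have norm at most $C(1+\|g_j\|)$. We treat separately each of the $K$ resulting sequences of commutators. Let $[u_j,v_j]$ be one of them. By Lemma~\ref{l.path}, both $u_j$ and $v_j$ are products of $N_j$ elements of $G([-30,30])$ of norm at most $C/\nu_j$.

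\medskip
\emph{Placing the factors along an orbit.} Fix $j$ and write $N=N_j$. Let $k=k_j$ be the least integer such that $\delta=100\cdot2^{-k}\leq1/(10N^2)$. Then $k\leq CN$. Put $B=2^{-k}[-30,30]$, so that $|B|<\delta$. The maps $\tilde u=\Delta^{-k}u_j\Delta^k$ and $\tilde v=\Delta^{-k}v_j\Delta^k$ can be written
$$\tilde u=u^{(N-1)}\cdots u^{(0)},\qquad \tilde v=v^{(N-1)}\cdots v^{(0)},$$
with factors in $G(B)$ of norm at most $C/\nu_j$. Define four elements of $G([-1,1])$:
\begin{itemize}
\item $\tau_j$ and $\tau'_j$ coincide on $[-\frac12,\frac12]$ with the translations by $\delta$ and by $N\delta$, and have norm at most $C/N$ (Lemma~\ref{l.basic}(2));
\item $U_j$ is the translated copy of $u^{(l)}$ on $B+l\delta$ for $0\leq l<N$, and the identity elsewhere;
\item $U'_j$ is the translated copy of $v^{(l)}$ on $B+lN\delta$ for $0\leq l<N$, and the identity elsewhere.
\end{itemize}
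We have
$$\tau_j^{-N}(\tau_jU_j)^N=(\tau_j^{-(N-1)}U_j\tau_j^{N-1})\cdots(\tau_j^{-1}U_j\tau_j)\,U_j .$$
With the notation (\ref{e.steps}), the factor $\tau_j^{-l}U_j\tau_j^l$ is supported in $B\cup Y$ and equals $u^{(l)}$ on $B$. So the product is supported in $B\cup Y$ and equals $\tilde u$ on $B$. Likewise ${\tau'_j}^{-N}(\tau'_jU'_j)^N$ is supported in $B\cup Y'$ and equals $\tilde v$ on $B$. By Lemma~\ref{l.basic}(3),
\begin{equation}\label{e.tower}
\big[\tau_j^{-N}(\tau_jU_j)^N,\ {\tau'_j}^{-N}(\tau'_jU'_j)^N\big]=[\tilde u,\tilde v].
\end{equation}

\emph{Gathering all the indices.} The norms of $\tau_j,\tau'_j,U_j,U'_j$ tend to $0$. Therefore the maps
$$T=\prod_jc^j\tau_jc^{-j},\qquad A=\prod_jc^j\tau_jU_jc^{-j}$$
and their primed analogues $T',A'$ belong to $\mathcal A$. We add them to $S$. Put
$$Q_j=c^{-j}T^{-N_j}A^{N_j}c^j,\qquad Q'_j=h\,c^{-j}{T'}^{-N_j}{A'}^{N_j}c^j\,h^{-1}.$$
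On $[-1,1]$, these maps are the two entries of the commutator (\ref{e.tower}). Outside $[-1,1]$, the support of $Q_j$ lies in $[-1,1]+10\ZZ$ and that of $Q'_j$ lies in $[4,6]+10\ZZ$. By Lemma~\ref{l.basic}(3) again,
$$[u_j,v_j]=\Delta^{k_j}[Q_j,Q'_j]\Delta^{-k_j}.$$
Thus $|g_j|_S\leq C_1(N_j+\log(j+1))$, where the constant $C_1$ is absolute and does not depend on $(\nu_j)$. We conclude by taking $\nu_j=\min(\omega_j/C_1,\log(j+1))$.
\end{demo}

\section{Proof of the main result}\label{s.main}

We first transfer Proposition~\ref{p.sequence} to the circle. We then prove Theorem~\ref{t.main}, taking Theorem~\ref{t.germ} for granted in the case of the interval.

\subsection{Proof of Theorem~\ref{t.sequence}}

Write $S^1=\RR/\ZZ$ and let $J$ be the arc $[\frac1{20},\frac{19}{20}]$. Let $S_0$ consist of the rotation by $\frac1{10}$ and of a fixed diffeomorphism $\kappa$ with $\kappa(x)=2x$ on $[-\frac1{20},\frac1{20}]$.

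\begin{clai}
Every $g\in\Diff^1_+(S^1)$ is a product of three maps $\gamma g'\gamma^{-1}$, where $g'$ is supported in $J$, and both $\|g'\|$ and $|\gamma|_{S_0}$ are at most $C(1+\|g\|)$.
\end{clai}

\begin{demo}[Proof of the claim]
By Lemma~\ref{l.basic}(2) there is $w$ with $w(0)=g(0)$ and $\|w\|\leq C$, supported in an arc of length $\frac34$. Then $w^{-1}g$ fixes $0$, and $L=\|w^{-1}g\|\leq\|g\|+C$.

Let $\rho=e^{-L}/20$. The map $w^{-1}g$ sends $[-\rho,\rho]$ into $[-\frac1{20},\frac1{20}]$. By the same lemma there is $v$ supported in $[-\frac14,\frac14]$, equal to $w^{-1}g$ on $[-\rho,\rho]$, with $\|v\|\leq L+C$. So $g=wvu$, where $u$ is the identity on $[-\rho,\rho]$ and $\|u\|\leq2L+C$.

Each of $w$ and $v$ is conjugated, by a rotation of angle in $\frac1{10}\ZZ$, to a map supported in $J$. For $p=\lceil L/\log2\rceil$, the map $\kappa^pu\kappa^{-p}$ is supported in $J$ and has norm at most $\|u\|+2p\|\kappa\|$.
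\end{demo}

Apply the claim to each $g_j$. Then apply Proposition~\ref{p.sequence}, in an arc slightly larger than $J$, to the three sequences obtained, with $\omega'_j=\min(\sqrt{\omega_j},\log(j+1))$ in place of $\omega_j$. We get a finite set $S\supset S_0$ such that
$$|g_j|_S\leq C(1+\omega'_j)(1+\|g_j\|)+C\log(j+1).$$
This gives the required bound for all large $j$. We add the finitely many remaining $g_j$ to $S$. \hfill$\Box$

\begin{rema}\label{r.sharp}
For every finite set $S$ one has $\|g\|\leq|g|_S\max_{s\in S}\|s\|$, so the first term is needed. The balls of $\langle S\rangle$ grow at most exponentially, so the second term is needed for a sequence of distinct rotations.

Finally, choose $g_j$ with $\|g_j\|=O(j)$ such that $\log Dg_j$ takes values differing by $j$ at two points at distance at most $e^{-j^2}$. Along a word of length $O(j)$ in $S$, the images of these two points stay at distance at most $e^{O(j)-j^2}$. By uniform continuity of the derivatives of the generators, the logarithm of the derivative of this word varies by $o(j)$ between the two points. So $|g_j|_S=O(j)$ is impossible, and $\omega_j$ cannot be taken constant.
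\end{rema}

\subsection{Proof of Theorem~\ref{t.main}}

We saw in the introduction that the condition is necessary. Conversely, let $f$ have no hyperbolic periodic point. Replacing $f$ by $f^2$, we may assume that it preserves the orientation. Since $|f^n|_S$ is subadditive, it is enough to obtain $|f^n|_S=o(n)$ along a subsequence. The following fact is classical.

\begin{lemm}\label{l.subexp}
One has $\|f^n\|=o(n)$.
\end{lemm}

\begin{demo}
Otherwise, averaging along orbit segments gives an invariant probability measure, and then an ergodic one, for which the integral of $\log Df$ is not zero. If $f$ has a periodic point, every ergodic measure is carried by a periodic orbit, and this orbit would be hyperbolic. If not, $f$ is a uniquely ergodic circle diffeomorphism. Then $\frac1n\log Df^n$ converges uniformly to that integral, which must vanish because $\int Df^n=1$.
\end{demo}

For the circle and the line, apply Theorem~\ref{t.sequence} or Proposition~\ref{p.sequence} with $g_j=f^j$ and $\omega_j=\big(j/(1+\|f^j\|)\big)^{1/2}$. This gives $|f^j|_S=o(j)$.

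Now let $f\in\Diff^1_+([0,1])$. We have $Df(0)=Df(1)=1$, so Theorem~\ref{t.germ} applies at both endpoints. Represent the generating germs by diffeomorphisms supported in $[0,\frac12]$ and $[\frac12,1]$ respectively. With $n_k=2^k$, we obtain a finite set $S\ni f$, elements $Z_k\in\langle S\rangle$ and numbers $x_k\in(0,\frac18)$ such that
$$|Z_k|_S=o(n_k),\qquad Z_k=f^{n_k}\ \mbox{ on }[0,x_k]\cup[1-x_k,1].$$
We have no control on $x_k$, and we compensate for this by taking a large power. Put
$$q_k=\lceil\log(1/x_k)\rceil,\qquad L_k=\|f^{n_k}\|,\qquad y_k=e^{-q_k(1+L_k)}.$$
If $x\leq y_k$, then $f^{in_k}(x)\leq x_k$ for $0\leq i<q_k$, and hence $Z_k^{q_k}(x)=f^{n_kq_k}(x)$. The same holds near $1$. So $Z_k^{-q_k}f^{n_kq_k}$ is supported in $[y_k,1-y_k]$.

Add to $S$ a diffeomorphism $\kappa$ of $[0,1]$ such that $\kappa(x)=2x$ and $\kappa(1-x)=1-2x$ for $x\leq\frac18$. For $p_k=\lceil q_k(1+L_k)/\log2\rceil$, the map
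$$g_k=\kappa^{p_k}Z_k^{-q_k}f^{n_kq_k}\kappa^{-p_k}$$
is supported in $[\frac18,\frac78]$. By Lemma~\ref{l.subexp} we have $p_k=o(n_kq_k)$, and also
$$\|g_k\|\leq2p_k\|\kappa\|+q_k(\|Z_k\|+L_k)=o(n_kq_k).$$
Apply Proposition~\ref{p.sequence} with $I=[0,1]$, $J=[\frac18,\frac78]$ and $\omega_k=\big(n_kq_k/(1+\|g_k\|)\big)^{1/2}$. After enlarging $S$ by finitely many elements, we get $|g_k|_S=o(n_kq_k)$. Therefore
$$f^{n_kq_k}=Z_k^{q_k}\kappa^{-p_k}g_k\kappa^{p_k}$$
has length $o(n_kq_k)$, and $f$ is distorted. \hfill$\Box$

\section{Long orbit segments}\label{s.segments}

We turn to Theorem~\ref{t.germ}. The condition $Df(0)=1$ is necessary, because $f\mapsto\log Df(0)$ is a homomorphism to $\RR$. From now on we fix a germ with $Df(0)=1$, and a representative $f\in\Diff^1_+([0,1])$ which is the identity near $1$. In this section we build short words which coincide with powers of $f$ away from the ends of long orbit segments.

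Let $P$ be the closed set of the fixed points at which $Df=1$. It contains $0$ and $1$. Let $X=[0,1]\setminus P$, and let $H\subset X$ be the set of the remaining fixed points. They are hyperbolic, hence isolated among the fixed points, and $H$ is closed and discrete in $X$. Note that two diffeomorphisms which coincide outside a compact subset of $X$ have the same germ at $0$.

\subsection{Choosing the lengths of the segments}

The segments must become long near $P$, but slowly enough for $f$ to remain almost affine on them.

In each component of the complement of the fixed points, choose an orbit $(x_i)_{i\in\ZZ}$, with $x_{i+1}=f(x_i)$. Let $\varepsilon_i$ be the maximum of $|\log Df|$ between $x_i$ and $x_{i+1}$, increased by a positive amount. We choose these amounts so that they tend to $0$ over the family of all the indices in all the components. Put
$$\mu(i)=\min_{e\in\ZZ}\Big(\varepsilon_e^{-1/2}+\frac{|i-e|}{20}\Big).$$
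The function $\mu$ is positive and $\frac1{20}$-Lipschitz, and $\varepsilon_i\leq\mu(i)^{-2}$. Define integers $i_l$ by $i_0=0$ and
$$i_{l+1}=i_l+\lceil\mu(i_l)\rceil\quad(l\geq0),\qquad i_{l-1}=i_l-\lceil\mu(i_l)\rceil\quad(l\leq0).$$

\begin{defi}
The compact interval $\sigma$ between $x_{i_l}$ and $x_{i_{l+1}}$ is called a \emph{stretch}. Its \emph{origin} is $x_{i_l}$, and its \emph{duration} is $m(\sigma)=i_{l+1}-i_l$.
\end{defi}

The durations stay bounded near a hyperbolic fixed point, so we stop before reaching it. For $p\in H$ choose compact intervals $J_p\subset J_p^*\subset X$ centered at $p$. We require that the $J_p^*$ be pairwise disjoint, and that $|J_p^*|/|J_p|\to\infty$ over $p\in H$. On each side of $p$, select a stretch contained in $J_p$, and discard all the stretches lying between it and $p$. From now on, only the remaining stretches are considered.

\begin{lemm}\label{l.stretch}
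\begin{enumerate}
\item Each compact subset of $X$ meets finitely many stretches, and $m(\sigma)\to\infty$.
\item If $m(\sigma)\geq20$, each stretch adjacent to $\sigma$ has duration between $m(\sigma)/2$ and $2m(\sigma)$.
\item If $m=m(\sigma)\geq20$, there is a $C^1$-embedding $\theta_\sigma\colon[-2m,2m]\to X$ sending $0$ to the origin of $\sigma$, such that
$$\theta_\sigma(t+1)=f(\theta_\sigma(t))\quad\mbox{and}\quad\Big|\log\frac{D\theta_\sigma(t)}{D\theta_\sigma(0)}\Big|\leq\frac5m$$
wherever these expressions are defined.
\end{enumerate}
\end{lemm}

\begin{demo}
(1) A compact subset of $X$ contains finitely many points of $H$. Remove from it small open neighborhoods of these points, which meet no stretch. What is left is a compact set without fixed points, so it meets finitely many of the intervals bounded by $x_i$ and $x_{i+1}$. This gives the first assertion.

Apply the same argument to the compact set $\{|\log Df|\geq\eta\}\subset X$. It shows that the indices with $\varepsilon_i\geq2\eta$ lie in the union of a finite set and of finitely many half-orbits converging to points of $H$. For any $M$, an index with $\mu(i)\leq M$ is within $20M$ steps of an index with $\varepsilon_e\geq M^{-2}$. So these indices also lie in a union of that form. Only finitely many stretches have an endpoint in such a union, and hence $m(\sigma)\to\infty$.

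(2) The durations $m,m'$ of two adjacent stretches are the values of $\lceil\mu\rceil$ at two indices at distance at most $\max(m,m')$. So $|m-m'|\leq1+\max(m,m')/20$.

(3) Let $x=x_{i_l}$ be the origin of $\sigma$. We have $m=\lceil\mu(i)\rceil$ for $i=i_l$ or $i=i_l+m$. If $|e-i_l|\leq2m$, then $\mu(e)\geq m-1-3m/20\geq4m/5$, and so $\varepsilon_e\leq2/m^2$.

Define $\theta_\sigma$ on $[0,1]$ by requiring that $\theta_\sigma(0)=x$, that $\theta_\sigma(1)=f(x)$, and that $D\theta_\sigma(t)$ be proportional to $Df(x)^t$. Extend it by the functional equation. It is $C^1$ because $D\theta_\sigma(1)=Df(x)D\theta_\sigma(0)$. The chain rule bounds the logarithm in the statement by $(2m+1)\cdot2/m^2\leq5/m$.
\end{demo}

The chart $\theta_\sigma$ may be decreasing, which is harmless. Conjugating by it changes norms by at most $10/m$.

\subsection{Short words for the translation}

Let $\sigma$ be a stretch of large duration $m$, and put
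$$s=m^{-1/2},\qquad w=m^{3/4}.$$
In the chart $\theta_\sigma$, the stretch is $[0,m]$ and $f$ is the translation by $1$. Consider the affine maps
$$a_+(t)=(1+s)t,\qquad a_-(t)=(1-s)t,\qquad b(t)=t+1/s.$$
These maps and their inverses move the points of $[0,m]$ by at most $2\sqrt m$. By Lemma~\ref{l.basic}(2), the restrictions of $a_+,a_-,b$ to $[w,m-w]$ extend to elements of $G([0,m])$ of norm $O(m^{-1/4})$. We carry these extensions to $\sigma$ by the chart, and we call $\theta_\sigma([2w,m-2w])$ the \emph{core} of $\sigma$. On the finitely many stretches whose duration is too small for this construction, we take the identity instead, and any compact subinterval of the interior as the core.

By Lemmas~\ref{l.stretch}(1) and~\ref{l.basic}(1), these maps glue into three diffeomorphisms $A_+,A_-,B$ of $[0,1]$. They fix every point of $P$, with derivative $1$.

\begin{prop}\label{p.words}
For each $k\geq1$ there is a word $W_k$ in $A_+,A_-,B$, of length $O(2^k/\sqrt k)$, which coincides with $f^{2^{k+1}}$ on all but finitely many cores.
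\end{prop}

\begin{demo}
Define integers $c_i$ by the polynomial identity
$$(\xi-\zeta)(\xi+\zeta)^k=\sum_{i=0}^{k+1}c_i\,\xi^i\zeta^{k+1-i},\qquad\mbox{that is,}\quad c_i=\binom k{i-1}-\binom ki .$$
As the binomial coefficients increase and then decrease, $\sum|c_i|=2\binom k{\lfloor k/2\rfloor}=O(2^k/\sqrt k)$. Put
$$W_k=\prod_{i=0}^{k+1}\big(A_+^iA_-^{k+1-i}\big)\,B^{c_i}\,\big(A_+^iA_-^{k+1-i}\big)^{-1}.$$
Its length $\ell_k$ is at most $\sum|c_i|+2(k+1)(k+2)$. The same word in the affine maps $a_+,a_-,b$ is the translation by
$$\frac1s\sum_ic_i(1+s)^i(1-s)^{k+1-i}=\frac1s\cdot2s\cdot2^k=2^{k+1},$$
whatever the value of $s$.

For fixed $k$, all but finitely many stretches satisfy $2\ell_k\sqrt m<w$. On such a stretch, the successive images of a point of $[2w,m-2w]$ along the word stay in $[w,m-w]$. There the generators are the affine maps. So $W_k$ is the translation by $2^{k+1}$ on the core, as is $f^{2^{k+1}}$.
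\end{demo}

\subsection{The gaps between the cores}

We call \emph{gaps} the closures of the components of the complement of the cores in $X$. They are compact, and each compact subset of $X$ meets finitely many of them. A gap of the \emph{first kind} surrounds the common endpoint of two stretches. A gap of the \emph{second kind} surrounds a point $p\in H$, and is contained in $J_p$. The gaps do not depend on $k$.

\begin{defi}
A countable family of compact intervals $V$ is \emph{sparse} if there are pairwise disjoint compact intervals $V^*\supset V$ in $[0,1]$, called \emph{windows}, such that both components of $V^*\setminus V$ have length at least $\rho_V|V|$, where $\rho_V\to\infty$.
\end{defi}

\begin{lemm}\label{l.sparse}
After removing finitely many gaps, the gaps of each kind form a sparse family, with windows contained in $X$.
\end{lemm}

\begin{demo}
For the second kind, take the windows $J_p^*$.

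Let $V$ be a gap of the first kind. It surrounds the origin of a stretch $\sigma$, of duration $m$, which we may assume large. Let $\sigma'$ be the preceding stretch, of duration $m'\leq2m$. The charts $\theta_{\sigma'}(m'+t)$ and $\theta_\sigma(t)$ agree at the integers. So $V\subset\theta_\sigma([-5m^{3/4},5m^{3/4}])$.

Take $V^*=\theta_\sigma([-m/5,m/5])$. By Lemma~\ref{l.stretch}(3), one can take $\rho_V$ of the order of $m^{1/4}$. By Lemma~\ref{l.stretch}(2), the two windows which meet a stretch of duration $m$ extend into it for at most $m/5+1$ and $2m/5+1$ iterates respectively. Hence the windows are disjoint.
\end{demo}

\section{Correcting the defects}\label{s.defects}

The words $W_k$ leave a defect in each gap, and these defects depend on $k$. We show here that finitely many generators correct all of them, at a cost which is linear in $k$.

\subsection{Diffeomorphisms with sparse support}

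\begin{prop}\label{p.sparse}
Consider a sparse family of intervals $V$, and maps $e_{k,V}\in G(V)$, $k\geq1$. Assume that for each fixed $k$, the norms $\|e_{k,V}\|$ tend to $0$ over the family. Then there are a finite set $S\subset\Diff^1_+([0,1])$ and elements $E_k\in\langle S\rangle$ such that $|E_k|_S\leq Ck$ and $E_k$ coincides with $\prod_Ve_{k,V}$ outside finitely many windows.
\end{prop}

\begin{demo}
By Lemma~\ref{l.comm} and an affine change of coordinates, we can write
$$e_{k,V}=\prod_{i=1}^K[u_{k,V,i},v_{k,V,i}].$$
The entries are supported in an interval $B_V\supset V$ of length $20|V|$, independent of $k$. For fixed $k$, their norms tend to $0$ over the family.

Let $N_V$ be the largest integer $N\geq1$ such that $1000N^3\leq\rho_V$ and such that all the entries attached to $V$ with $k\leq N$ have norm at most $1/N$. It exists for all but finitely many $V$, and $N_V\to\infty$. In the finitely many other windows, all the maps below are taken to be the identity.

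Fix $V$, and write $N=N_V$, $B=B_V$ and $\delta=21|V|$. Define the following elements of $G(V^*)$:
\begin{itemize}
\item $\tau$ and $\tau'$ coincide with the translations by $\delta$ and by $N\delta$ on the $(\rho_V|V|/2)$-neighborhood of $V$. By Lemma~\ref{l.basic}(2), we can take their norms at most $CN/\rho_V\leq C/N$.
\item $U_i$ is the translated copy of $u_{k,V,i}$ on $B+k\delta$ for $1\leq k\leq N$, and the identity elsewhere.
\item $U'_i$ is the translated copy of $v_{k,V,i}$ on $B+kN\delta$ for $1\leq k\leq N$, and the identity elsewhere.
\end{itemize}
All the intervals $B+e\delta$ with $|e|\leq N^2$ lie in the neighborhood on which $\tau$ and $\tau'$ are translations.

Let $k\leq N$. With the notation (\ref{e.steps}), the map $\tau^{-k}U_i\tau^k$ is supported in $B\cup Y$ and equals $u_{k,V,i}$ on $B$. The map ${\tau'}^{-k}U'_i{\tau'}^k$ is supported in $B\cup Y'$ and equals $v_{k,V,i}$ on $B$. By Lemma~\ref{l.basic}(3),
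\begin{equation}\label{e.extract}
\prod_{i=1}^K\big[\tau^{-k}U_i\tau^k,\ {\tau'}^{-k}U'_i{\tau'}^k\big]=e_{k,V}.
\end{equation}

The maps $\tau,\tau',U_i,U'_i$ have norm at most $C/N_V$. By Lemma~\ref{l.basic}(1) they glue, over all the windows, into a set $S$ of $2K+2$ diffeomorphisms of $[0,1]$. Let $E_k$ be the word on the left of (\ref{e.extract}), evaluated on these glued maps. It has length at most $4K(2k+1)$ and is the identity outside the windows. It equals $e_{k,V}$ on $V^*$ whenever $N_V\geq k$, which holds for all but finitely many $V$.
\end{demo}

\subsection{Proof of Theorem~\ref{t.germ}}

Put $R_k=W_k^{-1}f^{2^{k+1}}$. This diffeomorphism fixes every point of $P$, with derivative $1$. By Proposition~\ref{p.words}, it is the identity on all but finitely many cores.

Let $V$ be a gap. If $R_k$ is the identity on the two cores adjacent to $V$, its restriction to $V$ defines an element $e_{k,V}\in G(V)$. For the finitely many other gaps we put $e_{k,V}=\id$. For each $\eta>0$, the set $\{|\log DR_k|\geq\eta\}$ is a compact subset of $X$, so it meets finitely many gaps. Hence $\|e_{k,V}\|\to0$ for each fixed $k$. Moreover $R_k$ coincides with $\prod_Ve_{k,V}$ outside finitely many cores and gaps.

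By Lemma~\ref{l.sparse}, we may apply Proposition~\ref{p.sparse} to the gaps of each kind. We get two sequences of words $E_k,E'_k$, of length $O(k)$, in a fixed finite set of diffeomorphisms. Finitely many cores, gaps and windows form a compact subset of $X$, which stays away from $0$. Therefore, as germs at $0$,
$$f^{2^{k+1}}=W_kE_kE'_k .$$
The right-hand side has length $O(2^k/\sqrt k)$. We add $f$ to the generators, and subadditivity shows that $f$ is distorted. This proves Theorem~\ref{t.germ}, and with it the remaining case of Theorem~\ref{t.main}. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Av} A.~Avila, \emph{Distortion elements in $\Diff^\infty(\RR/\ZZ)$}, arXiv:0808.2334.

\bibitem{Ba} G.~Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. 35 (1972).

\bibitem{BG} C.~Bonatti and N.~Guelman, \emph{Smooth conjugacy classes of circle diffeomorphisms with irrational rotation number}, arXiv:1207.2508.

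\bibitem{CF} D.~Calegari and M.~Freedman, \emph{Distortion in transformation groups}, with an appendix by Y.~de Cornulier, Geom. Topol. 10 (2006).

\bibitem{Co} M.~Cohen, \emph{On the large-scale geometry of diffeomorphism groups of $1$-manifolds}, Forum Math. 30 (2018).

\bibitem{DE} L.~Dinamarca and M.~Escayola, \emph{Examples of distorted interval diffeomorphisms of intermediate regularity}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{EM} H.~Eynard-Bontemps and E.~Militon, \emph{Almost reducibility, distortion and local perfection for diffeomorphisms of one-manifolds}, arXiv:2507.13770.

\bibitem{EN} H.~Eynard-Bontemps and A.~Navas, \emph{How (not) to prove (un)distortion for diffeomorphisms of one-manifolds}, arXiv:2607.04001.

\bibitem{Fa} \'E.~Farinelli, \emph{Conjugacy classes of diffeomorphisms of the interval in $C^1$-regularity}, Fund. Math. 237 (2017).

\bibitem{LM} F.~Le Roux and K.~Mann, \emph{Strong distortion in transformation groups}, Bull. Lond. Math. Soc. 50 (2018).

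\bibitem{Ma} J.~Mather, \emph{Commutators of diffeomorphisms II}, Comment. Math. Helv. 50 (1975).

\bibitem{Mi} E.~Militon, \emph{\'El\'ements de distorsion de $\Diff^\infty_0(M)$}, Bull. Soc. Math. France 141 (2013).

\bibitem{Na1} A.~Navas, \emph{Sur les rapprochements par conjugaison en dimension $1$ et classe $C^1$}, Compos. Math. 150 (2014).

\bibitem{Na2} A.~Navas, \emph{(Un)distorted diffeomorphisms in different regularities}, Israel J. Math. 244 (2021).

\bibitem{NN} B.H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959).

\bibitem{Ts} T.~Tsuboi, \emph{On the foliated products of class $C^1$}, Ann. of Math. 130 (1989).

\end{thebibliography}

\end{document}
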